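\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\begin{document}
\title{On Non-Landing Rays of a Cremer Quadratic Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every quadratic polynomial with a Cremer cycle has an external
ray which accumulates both on the cycle and on the critical value, and that
uncountably many of its rays fail to land. This extends the non-landing
theorem of Douady and S{\o}rensen from generic rotation numbers to all
non-Brjuno ones.
\end{abstract}
\maketitle

\noindent
{\bf \S 1. Introduction.} After an affine change of coordinate, a quadratic
polynomial can be written as
$$P: z\mapsto z^2+v,$$
with critical point $0$ and critical value $v$. Its {\it filled Julia set}
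$K$ consists of the points with bounded orbit, and $\partial K$ is its
{\it Julia set}. A periodic point with multiplier $e^{2\pi i\theta}$,
$\theta$ irrational, is a {\it Siegel point} if the return map is
linearizable near it, and a {\it Cremer point} otherwise. The second case
occurs exactly when $\theta$ violates the Brjuno condition \cite{Yoc}.

Until \S 6 we assume that $P$ has such a point $\alpha$ of period one, and we
call $P$ a Siegel or a Cremer polynomial accordingly. Then $K$ is connected
and all other cycles are repelling, so $0$ is not periodic. The interior of
$K$ is empty in the Cremer case. In the Siegel case, each of its components
is eventually mapped onto the Siegel disk $\Delta$ (see \cite{Mil}).

A Cremer Julia set is never locally connected \cite{Sul}, so
Carath\'eodory's theorem does not guarantee that its external rays land. This
alone does not produce a ray which fails to land. For example, the comb
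$$([0,1]\times\{0\})\ \cup\ (\{0,1,\tfrac12,\tfrac13,\dots\}\times[0,1])$$
is not locally connected, and yet all of its rays land. Can all the rays of a
Cremer polynomial land? Douady and S{\o}rensen ruled this out for generic
$\theta$. We rule it out for every $\theta$.

The method comes from the work of Schleicher and Zakeri on biaccessible
points \cite{SZ}. They pass from a hedgehog to a circle map with irrational
rotation number, and exclude a cut point by spreading one boundary arc around
the circle. We apply this scheme to a hedgehog $M$ which contains the
critical point. If a certain ray stayed away from $v$, the iterates of the
circle map would have bounded derivatives along one small arc. Spreading that
arc carries the bound to the place where $M$ touches $-M$, and there the cut
point makes any such bound impossible.

\head{\S 2. Definitions.} Let $X\subset\C$ be a nondegenerate continuum which
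is {\it full}, that is, has connected complement. Choose a conformal
isomorphism $\Psi_X:\{|w|>1\}\to\C\setminus X$ fixing $\infty$. The
{\it rays of $X$} are the images of the radial lines. A ray
{\it accumulates} at $p\in X$ if $p$ lies in its closure, and {\it lands} at
$p$ if it accumulates nowhere else. We normalize $\Psi_K$ so that
$P(\Psi_K(w))=\Psi_K(w^2)$. The {\it external ray} $R_s$, $s\in\R/\Z$, is
the curve
$$R_s(r)=\Psi_K(re^{2\pi i s}),\qquad r>1,$$
so that $P(R_s)=R_{2s}$.

We use two classical facts about rays. By Lindel\"of's theorem \cite{Pom}, if
a path in $\{|w|>1\}$ ends at a point of the unit circle and its image under
$\Psi_X$ ends at $p$, then the corresponding ray lands at $p$. By the
{\it cut point criterion}, $X\setminus\{p\}$ is disconnected if and only if
at least two rays of $X$ land at $p$ (see \cite{McM}, \cite{SZ}).

We also use Julia's lemma \cite{Pom}. Let $\HH$ be the upper half-plane and
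let $\Phi:\HH\to\HH$ be holomorphic. If $\Phi$ extends holomorphically across
an interval around $x\in\R$ with real values there, then $\Phi'(x)>0$ and
\begin{equation}\label{julia}
|\Phi(z)-\Phi(x)|\ \le\ \frac{|\Phi(z)-\Phi(x)|^2}{\im\Phi(z)}\ \le\
\Phi'(x)\,\frac{|z-x|^2}{\im z}\qquad(z\in\HH).
\end{equation}
The Julia--Carath\'eodory theorem says that if $b\in\R$ and
$|\Phi(z)-b|^2/\im\Phi(z)$ is at most a constant times $|z|^2/\im z$, then
$(\Phi(z)-b)/z$ has a finite positive non-tangential limit at $0$.

\head{\S 3. Some Known Results.} The dynamical results on which we rely are
collected below.

\head{Theorem 1.} {\it Let $P$ be a Siegel or Cremer quadratic polynomial.}
\begin{enumerate}
\item[(a)] {\it The critical point is recurrent} \cite{Man}.
\item[(b)] {\it Every external ray with rational angle lands, and every
repelling periodic point is the landing point of a periodic ray} \cite{Mil}.
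\item[(c)] {\it In the Cremer case, infinitely many repelling cycles are
entirely contained in any given neighborhood of $\alpha$} \cite{Yoc}.
\item[(d)] {\it There is a full continuum which contains $\alpha$ and $0$ and
is mapped homeomorphically onto itself by $P$} \cite{DL}.
\end{enumerate}

\medskip
The continuum in (d) is the {\it Mother Hedgehog} of Dudko and Lyubich. Their
theorem is deep, but we need only the statement above, which is also recalled
in \cite{DLi}.

Part (a) will be used in the following form:
\begin{equation}\label{rec}
\parbox{0.82\textwidth}{for each $\gamma\in\R/\Z$ there are integers
$n_j\to\infty$ such that $P^{\circ n_j}(0)\to0$ and $n_j\gamma\to0$.}
\end{equation}
Indeed, consider all limits of $n_j\gamma$ along sequences $n_j\to\infty$
with $P^{\circ n_j}(0)\to0$. They form a nonempty closed subset of $\R/\Z$.
This set is closed under addition, by continuity of the iterates of $P$.
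Hence it contains $0$.

The closest earlier result is ``Douady's non-landing theorem'' \cite{Sor}.
There, Cremer polynomials are obtained as limits of repeated parabolic
perturbations. When the perturbations alternate sides, some ray accumulates
at both $\alpha$ and $-\alpha$. When they are one-sided, the construction
gives a ray which accumulates at $\alpha$ and has $-\alpha$ in its
impression, and this does not decide whether it lands. Kiwi \cite{Kiw} proved
that no ray lands at the critical point of a Cremer quadratic polynomial.
Impressions of rays are studied in \cite{BO}, and the geometry of the Mother
Hedgehog and its preimages in \cite{DLi} and \cite{DLL}. To our knowledge,
the existence of a non-landing ray for arbitrary non-Brjuno $\theta$ has
remained open.

\head{\S 4. Hedgehogs.} We begin by trimming the Mother Hedgehog.

\head{Proposition 2.} {\it There is a continuum $M$ as in Theorem {\rm 1(d)}
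such that $M\setminus\{0\}$ and $M\setminus\{v\}$ are connected.}

\medskip
The properties in Theorem 1(d) pass to decreasing intersections, so by Zorn's
lemma there is a minimal continuum $M$ which has them. Write $f=P|_M$. Since
$f(0)=v$, it is enough to treat $M\setminus\{0\}$. Suppose this set is
disconnected, and let $B$ be a nonempty open and closed subset of it with
$\alpha\notin B$. Then $B\cup\{0\}$ and $M\setminus B$ are continua. For
$k\in\Z$ put $c_k=f^{\circ k}(0)$ and $B_k=f^{\circ k}(B)$. The points $c_k$
are distinct, and $B_k$ is open and closed in $M\setminus\{c_k\}$.

Assume first that some $c_k$ lies in $B$. The $\omega$-limit set of $0$
contains $0$ and is invariant under $f^{\pm1}$, so it contains $c_k$. Thus
$c_m\in B$ for some $m>0$. The connected set $M\setminus B$ avoids $c_m$ and
contains $\alpha\notin B_m$, so it is disjoint from $B_m$. In other words,
$f^{\circ m}(B\cup\{0\})\subset B$. All the points $c_{jm}$, $j\ge1$, then
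lie in the compact set $f^{\circ m}(B\cup\{0\})$, which does not contain $0$.
This contradicts (\ref{rec}) with $\gamma=1/m$.

Therefore $c_j\notin B_k$ for all $j$ and $k$. For $j\ne k$, the continuum
$B_j\cup\{c_j\}$ avoids $c_k$ and is not contained in $B_k$, so it is
disjoint from $B_k$. Put $M_N=M\setminus\bigcup_{|k|\le N}B_k$. Collapsing
each of these $B_k$ to $c_k$ retracts $M$ onto $M_N$, so $M_N$ is a
continuum. It is also full. For a bounded component of $\C\setminus M_N$
would lie in $M$, hence in a single $B_k$, and its boundary would be
contained in $\{c_k\}$. Now $\bigcap_NM_N$ has all the properties in Theorem
1(d) and is smaller than $M$. This contradiction proves the proposition.

\medskip
Fix this $M$ and keep the notation $f=P|_M$. Clearly $M\subset K$. In the
Siegel case $M$ meets every invariant circle in $\Delta$, so $\Delta\subset M$.

P\'erez-Marco \cite{Per} associates an analytic circle diffeomorphism to a
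hedgehog near which $P$ is univalent. We adapt his construction to $M$. Since
$f$ is injective, $M\cap(-M)=\{0\}$. Thus $0$ disconnects the full continuum
$P^{-1}(M)=M\cup(-M)$, and a ray of this continuum lands at $0$. Its image
under $P$ is a ray of $M$ landing at $v$. Consider the universal covering
$$E:\HH\to\C\setminus M,\qquad E(z)=\Psi_M(e^{-2\pi iz}),$$
and denote the ray $\{E(x+iy):y>0\}$ by $\ell_x$. We normalize $\Psi_M$ so
that $\ell_0$ lands at $v$. By Proposition 2 and the cut point criterion, no
other ray of $M$ lands at $v$, and at most one lands at $0$.

The polynomial $P$ has two inverse branches on
$\C\setminus(\ell_0\cup\{v\})$. As $M\setminus\{v\}$ is connected, one of
them, say $g$, agrees with $f^{-1}$ on $M\setminus\{v\}$. Let $L$ be the
holomorphic square root of $E-v$ on $\HH$ which equals $g\circ E$ on the
half-strip $S=\{z\in\HH:0<\operatorname{Re}z<1\}$. Then
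\begin{equation}\label{L}
P\circ L=E,\qquad L(z+1)=-L(z).
\end{equation}
Since $L$ omits $M$, we can write $L=E\circ G$ with $G:\HH\to\HH$
holomorphic. For $k\in\Z$ set
$$G_k(z)=G(z-k)+k.$$
Each $G_k$ maps $\HH$ to $\HH$ and satisfies $P\circ E\circ G_k=E$.

\head{Proposition 3.} {\it The map $G$ extends holomorphically across
$(0,1)$, and sends this interval increasingly onto an interval $(a,a+1)$.
Consequently there is a homeomorphism $F:\R\to\R$ with $F(x+1)=F(x)+1$ and
$F^{-1}=G_k$ on $(k,k+1)$. The rotation number $\rho$ of $F$ is irrational.}

\medskip
Let $z\in S$ tend to a point of $(0,1)$, and let $w$ be a limit point of
$L(z)$. Then $P(w)\in M$. Either $P(w)=v$ and $w=0$, or $w=g(P(w))$. In both
cases $w\in M$, so $\im G(z)\to0$. By Schwarz reflection, $G$ extends to the
slit plane $\Omega=(\C\setminus\R)\cup(0,1)$, and $G'>0$ on $(0,1)$. Since
$L$ is injective on $S$, the set $G(S)$ is disjoint from $G(S)+1$. Hence
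$G$ maps $(0,1)$ onto an interval $(a,b)$ with $a<b\le a+1$.

As $y\to0^+$, the hyperbolic distance in $\Omega$ between $y$ and $iy$ stays
bounded. Since $G$ maps $\Omega$ into $(\C\setminus\R)\cup(a,b)$ and
$G(y)\to a$, the Schwarz lemma gives $G(iy)\to a$. Also
$E(G(iy))=L(iy)\to0$, so $\ell_a$ lands at $0$ by Lindel\"of's theorem. The
same argument at $1$ shows that $\ell_b$ lands at $0$. Therefore $b=a+1$.

If $x\notin\Z$ and $\ell_x$ lands at $p$, then $p\ne v$, and Lindel\"of's
theorem shows that $\ell_{F^{-1}(x)}$ lands at $g(p)=f^{-1}(p)$. We have just
seen that the same conclusion holds for $x\in\Z$. Because $v$ is not
periodic, it follows that $0$ is not periodic for $F$ modulo $1$.

Suppose now that $\rho=p/q$. The map $T=F^{\circ q}-p$ has fixed points, but
$0$ is not one of them. Take a complementary interval of its fixed point set.
One endpoint $x$ attracts this interval under $T$. The orbit of $x$ under $F$
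avoids $\Z$, so $T$ extends holomorphically near $x$, preserves the upper
half-plane there, and satisfies $E\circ T=P^{\circ q}\circ E$. The fixed
point $x$ is attracting or parabolic. In both cases some nonempty open set
$O\subset\HH$ has a $T$-orbit which stays in $\HH$ and close to $x$. The
points of the open set $E(O)$ then have bounded $P$-orbits which never meet
$M$. This is impossible, since the interior of $K$ is either empty or
eventually mapped into $\Delta\subset M$. The proposition is proved.

\medskip
Note that $F$ is analytic, with positive derivative, outside $a+\Z$. By
Poincar\'e's theorem there is a continuous nondecreasing $h:\R\to\R$ with
$$h(0)=0,\qquad h(x+1)=h(x)+1,\qquad h(F(x))=h(x)+\rho.$$
We need two properties of $F$ at its singular value $0$. The second is where
the contact between $M$ and $-M$ enters.

\head{Proposition 4.} {\it
{\rm (a)} The point $0$ is not in the interior of $h^{-1}(0)$.

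{\rm (b)} As $x$ tends to $0$ from at least one of the two sides,
$$\frac{F^{-1}(x)-F^{-1}(0)}{x}\longrightarrow+\infty.$$}

If (a) fails, then $a=F^{-1}(0)$ is interior to the interval $h^{-1}(-\rho)$.
Modify $F$ near $a$, inside this interval, and likewise near the integer
translates of $a$, so that it becomes a $C^\infty$ diffeomorphism. The
relation $h\circ F=h+\rho$ is not affected. The new map has irrational
rotation number and the wandering interval $h^{-1}(0)$, contrary to Denjoy's
theorem.

If (b) fails, the mean value theorem gives two sequences in $(0,1)$, tending
to $0$ and to $1$, on which $G'$ is bounded. Pass to the limit in
(\ref{julia}) along these sequences and apply the Julia--Carath\'eodory
theorem. We find $\kappa,\kappa'\in(0,\infty)$ such that, as $r\to0^+$,
$$\frac{G(rz)-a}{r}\to\kappa z,\qquad \frac{G(rz+1)-a-1}{r}\to\kappa'z$$
locally uniformly in $\HH$. By Hurwitz's theorem, for small $r$ there are
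$z,z'\in\HH$ close to $0$ with $G(z)=a+ir$ and $G(z'+1)=a+1+ir$. Applying $E$
and using (\ref{L}), we get $L(z)=-L(z')$. Hence $E(z)=E(z')$, so $z=z'$ and
$L(z)=0$. But $L$ omits $M$, which contains $0$.

\head{\S 5. The Theorem.} We are ready for the main result.

\head{Theorem 5.} {\it Every Siegel or Cremer quadratic polynomial has an
external ray $R_t$ which accumulates at the critical value $v$. In the Cremer
case, $R_t$ also accumulates at the fixed point $\alpha$, and therefore does
not land. In that case there are uncountably many external rays which
accumulate at $\alpha$ without landing.}

\medskip
We first choose the ray. Put $E_K(z)=\Psi_K(e^{-2\pi iz})$ for $z\in\HH$.
Since $M\subset K$, there is a holomorphic map $\iota:\HH\to\HH$ with
$E\circ\iota=E_K$, and it satisfies $\iota(z+1)=\iota(z)+1$. The function
$L\circ\iota$ is a continuous choice of $P$-preimage of $E_K$, so it equals
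$E_K(z/2)$ or $E_K((z+1)/2)$. It follows that $G(\iota(z))=\iota((z+m)/2)$
for some integer $m$. Replacing $\iota$ by $\iota+m$, we may assume $m=0$.
Then
\begin{equation}\label{half}
G_k(\iota(z))=\iota\Big(\frac{z+k}{2}\Big)\qquad(k\in\Z).
\end{equation}
Let $k_n=\lfloor n\rho\rfloor$, so that $F^{\circ n}(0)\in(k_n,k_n+1)$ for
$n\ge1$. Define
$$s_n=\sum_{j=1}^\infty 2^{-j}k_{n+j}\quad(n\ge0),\qquad t=-s_0\pmod 1.$$
The sequence $s_n-k_n$ is bounded, and $s_{n-1}=(s_n+k_n)/2$. In particular
$2^nt=-s_n$ modulo $1$. The curve
$$\Gamma=\{\iota(s_0+iy):y>0\}\subset\HH$$
is a lift of $R_t$ under $E$.

We claim that $\Gamma$ comes arbitrarily close to $0$. Suppose instead that
it avoids the disk $|z|<2\delta$ for some $\delta>0$. Consider the
holomorphic self-map $\Phi_n=G_{k_1}\circ\cdots\circ G_{k_n}$ of $\HH$ and
the point $\zeta_n=\iota(s_n+i)$. By (\ref{half}),
$$\Phi_n(\zeta_n)=\iota(s_0+2^{-n}i)\in\Gamma.$$
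Moreover, the points $\zeta_n-k_n$ lie in a compact subset of $\HH$. Let
$$T_n=\{y\in\R: F^{\circ j}(y)\in(k_j,k_j+1)\mbox{ for }1\le j\le n\}.$$
If $y\in T_n$, then $\Phi_n$ extends across the real axis near
$x=F^{\circ n}(y)$, where it is the inverse of $F^{\circ n}$. Inequality
(\ref{julia}) gives
$$|\Phi_n(\zeta_n)-y|\le\frac{C_0}{(F^{\circ n})'(y)},$$
with $C_0$ independent of $n$ and $y$. The left side exceeds $\delta$ when
$|y|<\delta$. So, with $C=C_0/\delta$,
\begin{equation}\label{bound}
(F^{\circ n})'\le C\quad\mbox{on } T_n\cap(-\delta,\delta),
\qquad\mbox{for all } n\ge1.
\end{equation}

We now carry this bound around the circle. Let $p_n/q_n$ be the convergents
of $\rho$ and let $\eta_n=q_n\rho-p_n$; below, $n$ is large. The numbers
$\eta_n$ alternate in sign, $|\eta_n|$ decreases to $0$, and
$|j\rho-p|\ge|\eta_n|$ for all integers $p$ and $0<j<q_{n+1}$. Because of the
semiconjugacy $h$, the points $F^{\circ j}(0)-p$ are ordered on the line in
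the same way as the numbers $j\rho-p$. Let $I_n$ be the closed interval
between $0$ and $F^{\circ q_n}(0)-p_n$, and let $J_n$ be the closed interval
between $0$ and $F^{\circ(-q_n)}(0)+p_n$. They lie on opposite sides of $0$,
and
$$I_n=F^{\circ q_n}(J_n)-p_n,\qquad J_{n+1}\subset I_n.$$
The interior of $U_n=I_n\cup J_n$ contains no point $F^{\circ(-j)}(0)+p$ with
$0<j<q_{n+1}$. It is therefore contained in $T_j$ for all these $j$. In
particular, by (\ref{bound}),
\begin{equation}\label{sides}
|I_n|\le C|J_n|\qquad\mbox{whenever } J_n\subset(-\delta,\delta).
\end{equation}

By Proposition 4(a), $|J_n|\to0$ along the even or along the odd integers.
Then (\ref{sides}) and the inclusion $J_{n+1}\subset I_n$ show that
$|J_n|\to0$ along all integers. Using (\ref{sides}) again,
$U_n\subset(-\delta,\delta)$ for all large $n$.

The endpoints of $F^{\circ q_{n+1}}(U_n)-p_{n+1}$ are sent by $h$ to
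$\eta_{n+1}\pm\eta_n$. Both $0$ and $-\eta_n$ lie strictly between these two
numbers, so this interval contains $J_n$. Thus
$$F^{-1}(J_n)\subset F^{\circ(q_{n+1}-1)}(U_n)-p_{n+1}.$$
From (\ref{bound}) and (\ref{sides}) we conclude that
$$|F^{-1}(J_n)|\le C|U_n|\le C(1+C)|J_n|.$$
The intervals $J_n$ shrink to $0$ and lie alternately on its two sides. This
contradicts Proposition 4(b) and proves the claim.

It follows that $\Gamma$ meets the semicircle
$\Sigma_r=\{z\in\HH:|z|=r\}$ for every small $r$. Let $\lambda(r)$ be the
length of $E(\Sigma_r)$. The map $E$ is bounded and injective on
$\{z\in\HH:|z|<1/2\}$, so the Cauchy--Schwarz inequality gives
$$\int_0^{1/2}\frac{\lambda(r)^2}{r}\,dr<\infty.$$
Hence $\lambda(r_j)\to0$ for some sequence $r_j\to0$. The arc
$E(\Sigma_{r_j})$ contains a point of $R_t$. It also contains $E(ir_j)$,
which tends to $v$. Therefore $R_t$ accumulates at $v$.

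\medskip
From now on, let $P$ be a Cremer polynomial. To see that $R_t$ accumulates at
$\alpha$, we adapt the separation argument of Kiwi \cite{Kiw}. Let $Z$ be the
closure of $R_t$ in $\C$, and suppose that $\alpha\notin Z$. The component
$V$ of $\C\setminus Z$ which contains $\alpha$ is simply connected, and
$v\notin V$ by what we have just proved. So $P^{-1}(V)$ consists of two
disjoint domains $U$ and $-U$, with $\alpha\in U$. Both are components of
$\C\setminus P^{-1}(Z)$.

The two preimages of $R_t$ divide $\C\setminus K$ into two open sectors.
These are connected, disjoint from $P^{-1}(Z)$, and interchanged by
$z\mapsto-z$. If $U$ meets one of them, then it contains that sector and $-U$
contains the other. Hence the angles of all rays landing in $U$ belong to one
half-circle $A$, whose endpoints are the two halves of $t$. By Theorem 1(b)
and (c), $A$ contains infinitely many periodic orbits of the doubling map.

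On the other hand, doubling on $A$ extends to a monotone circle map of degree
one, which is constant outside $A$. All periodic orbits of such a map have
the same period, and doubling has only finitely many orbits of a given
period. This contradiction shows that $\alpha\in Z$. Since $\alpha\ne v$, the
ray $R_t$ does not land. By Theorem 1(b), $t$ is irrational.

\medskip
It remains to produce uncountably many rays. By (\ref{rec}), there are
$n_j\to\infty$ with $P^{\circ n_j}(v)\to v$ and $n_j\rho\to0$ modulo $1$. No
positive multiple of $\rho$ is an integer, so the series defining $s_n$ shows
that $s_{n_j}\to s_0$ modulo $1$. In other words, $2^{n_j}t\to t$.

Take an open disk $D$ around $v$ with $\alpha\notin\overline D$, and put
$$X=\{2^kt: k\ge0,\ P^{\circ k}(v)\in D\}\subset\R/\Z.$$
If $2^kt\in X$, then for large $j$ the angles $2^{k+n_j}t$ belong to $X$,
differ from $2^kt$, and converge to it. So $\overline X$ is a nonempty
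perfect set. For $N\ge1$, let $X_N$ be the set of $s\in\overline X$ for which
the arc $\{R_s(r):1<r<1+1/N\}$ meets both $D$ and the open disk of radius
$1/N$ around $\alpha$. This set is open in $\overline X$. It contains $X$,
because $R_{2^kt}$ accumulates at $P^{\circ k}(v)$ and at $\alpha$. By
Baire's theorem, $\bigcap_NX_N$ is uncountable. Each of the corresponding
rays accumulates at $\alpha$ and at a point of $\overline D$. This completes
the proof of Theorem 5.

\medskip
The argument uses only that $\rho$ is irrational. We expect that
$\rho=-\theta$ modulo $1$, the sign being due to the orientation of $E$, but
we neither prove nor use this.

\head{\S 6. Higher Periods.} Renormalization removes the restriction to fixed
points.

\head{Corollary 6.} {\it Let $P$ be a quadratic polynomial with a Cremer
cycle. Then some external ray accumulates both at the critical value and at a
point $\alpha$ of the cycle, and uncountably many rays accumulate at $\alpha$
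without landing.}

\medskip
Let the period be $p>1$. The theory of tuning (\cite{DH}, \cite{Mil2})
provides the following objects:
\begin{enumerate}
\item[(i)] a quadratic-like restriction $P^{\circ p}:W'\to W$ with critical
value $v$, whose filled Julia set $K_0$ is connected and contains a point
$\alpha$ of the cycle;
\item[(ii)] a Cremer quadratic polynomial $Q$ and a homeomorphism $\chi$
between neighborhoods of $K_0$ and of the filled Julia set $K_Q$ of $Q$,
which conjugates $P^{\circ p}$ to $Q$ and sends $\alpha$ to the Cremer fixed
point;
\item[(iii)] a Cantor set $\Theta$ of angles, mapped two-to-one onto itself
by $\sigma:s\mapsto2^ps$, such that the parts of the rays $R_s$,
$s\in\Theta$, below a fixed equipotential lie in $W'$.
\end{enumerate}
By Theorem 5, it suffices to show that every external ray of $Q$ has the same
accumulation set as the tail of $\chi(R_s)$ for some $s\in\Theta$.

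As $r\to1$, the point $R_s(r)$ stays in $W'$ for more and more iterates of
$P^{\circ p}$. It therefore approaches $K_0$, uniformly in $s\in\Theta$. So
for some $r_0>1$ the function $w_s(r)=\Psi_{K_Q}^{-1}(\chi(R_s(r)))$ is
defined and continuous on $\Theta\times(1,r_0]$, and
$$w_s(r)^2=w_{\sigma(s)}\big(r^{2^p}\big)\qquad\mbox{when } r^{2^p}\le r_0.$$
Put $r_n=r_0^{2^{-np}}$. Iterate this relation and use the compactness of
$\Theta\times[r_1,r_0]$. We find that on $[r_{n+1},r_n]$ the quantity
$\log|w_s(r)|$ is comparable to $2^{-n}$, and the oscillation of
$\arg w_s(r)$ is $O(2^{-n})$, uniformly in $s$. Hence, as $r\to1$, the path
$w_s(r)$ converges non-tangentially to a point $e^{2\pi i b(s)}$, and
$b:\Theta\to\R/\Z$ is continuous.

If $s'$ and $s''$ are the two $\sigma$-preimages of $s$ in $\Theta$, then
$w_{s'}=-w_{s''}$ near $r=1$. So $b(s')$ and $b(s'')$ are the two halves of
$b(s)$. The nonempty closed set $b(\Theta)$ thus contains both halves of each
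of its elements, and must be the whole circle.

Finally, non-tangential convergence means that the tails of $\chi(R_s)$ and
of the ray of $Q$ with angle $b(s)$ stay within bounded hyperbolic distance
of each other in $\C\setminus K_Q$. The density of the hyperbolic metric
tends to infinity at $K_Q$, so the two accumulation sets coincide. This
proves the corollary.

\end{document}
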